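\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Best constants in the Hardy--Littlewood inequalities]{The best constants in the Hardy--Littlewood inequalities for Fourier coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constants in the 1927 inequalities of Hardy and Littlewood for Fourier and Taylor coefficients. If $1<p\le2$, then
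$$
\sum_{n\in\Z}(|n|+1)^{p-2}|\widehat f(n)|^p\le
\frac{2\pi}{\bigl(2\,\Gamma(1/p)\cos\frac{\pi}{2p}\bigr)^{p}}\,\|f\|_{L^p(\T)}^p .
$$
The inequality is reversed for $2\le p<\infty$, and the constant is optimal in both ranges. On the Hardy space $H^p$ the best constant is $\pi/\Gamma(1/p)^p$. This holds for all $p\ge1/2$, and for all $p>0$ after a shift of the index. The case $p=1$ is Hardy's inequality, whose constant $\pi$ is the norm of the Hilbert matrix. As in the theory of that matrix, we express the weights through moments on $[0,1)$ and reduce the problem to an integral estimate along the radius. The argument also applies to weighted Bergman spaces. Finally, we obtain the best constant in Pitt's inequality on the line whenever the two Lebesgue exponents are equal.
\end{abstract}

\maketitle

\section{Introduction}

The entries of the Hilbert matrix are moments of Lebesgue measure,
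\begin{equation}\label{moments}
\frac1{n+k+1}=\int_0^1r^{n+k}\,dr,\qquad n,k\ge0 .
\end{equation}
Hence Hilbert's inequality, which says that this matrix has norm at most $\pi$ on $\ell^2$, is an estimate along a radius of the unit disc $\D$:
\begin{equation}\label{hilbert}
\int_0^1\Bigl(\sum_{n\ge0}|a_n|r^n\Bigr)^2dr\le\pi\sum_{n\ge0}|a_n|^2 .
\end{equation}
For $0<p<\infty$ and $f(z)=\sum_{n\ge0}a_nz^n$ analytic in $\D$, write
$$
M_p^p(r,f)=\frac1{2\pi}\int_0^{2\pi}|f(re^{i\theta})|^p\,d\theta,\qquad
\|f\|_{H^p}=\sup_{0<r<1}M_p(r,f).
$$
Every function in the Hardy space $H^1$ is a product of two functions in $H^2$, and this turns \eqref{hilbert} into Hardy's inequality
\begin{equation}\label{hardy}
\sum_{n\ge0}\frac{|a_n|}{n+1}\le\pi\|f\|_{H^1}.
\end{equation}
In both \eqref{hilbert} and \eqref{hardy} the constant $\pi$ is best possible. We refer to \cite{Du} for this material.

Hardy and Littlewood \cite{HL} extended \eqref{hardy} to all exponents. They proved that
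\begin{equation}\label{HLH}
\sum_{n\ge0}(n+1)^{p-2}|a_n|^p\le C\|f\|_{H^p}^p,\qquad 0<p\le2,
\end{equation}
and that, on the unit circle $\T$ with normalized measure,
\begin{equation}\label{HLL}
\sum_{n\in\Z}(|n|+1)^{p-2}|\widehat f(n)|^p\le C\|f\|_{L^p(\T)}^p,\qquad 1<p\le2 .
\end{equation}
Both inequalities are reversed for $p\ge2$ (see \cite[Chapter 6]{Du} and \cite[Chapter XII]{Zy}). The usual proofs go through Marcinkiewicz interpolation and do not give the best constants. If $p$ is an even integer, the problem concerns a positive multilinear form and can be treated by H\"older's inequality. To our knowledge, the best constants have not been determined outside such special exponents.

More is known about some neighbouring inequalities. The sharp Hausdorff--Young inequality on the line is due to Babenko for special exponents and to Beckner in general \cite{Be75}. Its version with power weights, which contains the analogue of \eqref{HLL} for Fourier integrals, is Pitt's inequality \cite{Pi}. Herbst \cite{He} and Beckner \cite{Be95} found the best constant in Pitt's inequality on $L^2$ (see also \cite{Ya,Ei}). In the disc, define $c_\lambda(n)$ for $\lambda>0$ by
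$$
f_\lambda(z)=(1-z)^{-\lambda}=\sum_{n\ge0}c_\lambda(n)z^n,\qquad
c_\lambda(n)=\frac{\Gamma(n+\lambda)}{\Gamma(\lambda)\,n!}.
$$
Kulikov \cite{Ku} proved the sharp inequality
\begin{equation}\label{ell2}
\sum_{n\ge0}\frac{|a_n|^2}{c_{2/p}(n)}\le\|f\|_{H^p}^2,\qquad 0<p\le2,
\end{equation}
which had been conjectured in \cite{BOSZ} on the basis of results of Carleman and Burbea. Llinares \cite{Ll} proved the reverse inequality for $p>2$, and Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ} placed both results in one scale of contractive inequalities. Note that \eqref{ell2} gives no bound for the sum in \eqref{HLH} when $p<2$. For the sequence $a_n=n^{1/p-1}(\log n)^{-1/p}$, $n\ge2$, the series in \eqref{ell2} converges and the one in \eqref{HLH} diverges.

Our purpose is to find the best constants in \eqref{HLH} and \eqref{HLL}. Our argument resembles in outline the one by which Aguilar-Hern\'andez, Galanopoulos and de la Rosa \cite{AGR} treat the Hilbert matrix on analytic tent spaces, and which has its roots in \cite{DS,DJV}. They use moment representations like \eqref{moments} to pass to an integral over $[0,1)$. That integral is estimated by H\"older's inequality and a Carleson type embedding on the radius, and lower bounds come from the functions $f_\lambda$. In order to reach the best constants, we must choose the moments and the embedding so that no step loses anything on $f_\lambda$ in the limit.

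It costs nothing to include the weighted Bergman spaces. For $\alpha>-1$ let
$$
\|f\|_{A^p_\alpha}^p=(\alpha+1)\int_\D|f(z)|^p(1-|z|^2)^\alpha\,dA(z),
$$
where $dA$ is normalized area measure, and put $A^p_{-1}=H^p$. The embedding that we need is the following one, in which $B$ is the Beta function.

\begin{proposition}\label{radial}
Let $0<p<\infty$ and $\alpha\ge-1$, and put $b=(\alpha+2)/2$ and $\gamma=(\alpha+2)/p$. Let $f(z)=\sum_{n\ge0}a_nz^n$ be analytic in $\D$. If $p\le2$, then
\begin{equation}\label{eq:radial}
\int_0^1\Bigl(\sum_{n\ge0}\frac{|a_n|^2}{c_\gamma(n)}\,r^n\Bigr)^{p/2}r^{b-1}(1-r)^{b-1}\,dr
\le B(b,b)\,\|f\|_{A^p_\alpha}^p .
\end{equation}
If $p\ge2$, the reverse inequality holds.
\end{proposition}

To prove it, we write $\|f\|_{A^p_\alpha}^p$ exactly as an average, over the dilations of $f$, of a functional of half the order. We then apply the inequality of \cite{BKSZ} to each dilation. Proposition~\ref{radial} leads to a sharp coefficient inequality whose weights are built from the moments of $r^{b-1}(1-r)^{\gamma-1}dr$.

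\begin{proposition}\label{beta}
With the notation of Proposition~\ref{radial}, if $p\le2$ then
\begin{equation}\label{eq:beta}
\sum_{n\ge0}c_\gamma(n)^{1-p}B(n+b,\gamma)\,|a_n|^p\le B(b,b)\,\|f\|_{A^p_\alpha}^p .
\end{equation}
If $p\ge2$, the reverse inequality holds. In both cases the constant $B(b,b)$ is best possible.
\end{proposition}

The weights in \eqref{eq:beta} are asymptotic to $\Gamma(\gamma)^pn^{p-3-\alpha}$. For $\alpha>-1$ this is therefore a sharp form of the Hardy--Littlewood inequality for Bergman spaces (compare \cite{Zh}). For $\alpha=-1$ the weights lie on the correct side of their asymptotic value, and we obtain the best constant in \eqref{HLH}.

\begin{theorem}\label{mainH}
Let $0<p<\infty$ and $\kappa\ge\max\{\frac12,\frac1{2p}\}$, and put
$$
C_p=\frac{\pi}{\Gamma(1/p)^p}.
$$
Let $f(z)=\sum_{n\ge0}a_nz^n$ be analytic in $\D$.
\begin{itemize}
\item[(i)] If $p\le2$, then $\sum_{n\ge0}(n+\kappa)^{p-2}|a_n|^p\le C_p\|f\|_{H^p}^p$.
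\item[(ii)] If $p\ge2$, then $\sum_{n\ge0}(n+\kappa)^{p-2}|a_n|^p\ge C_p\|f\|_{H^p}^p$.
\end{itemize}
In both cases $C_p$ is best possible.
\end{theorem}

The classical choice $\kappa=1$ is allowed for every $p\ge1/2$. The values $C_1=\pi$ and $C_2=1$ correspond to \eqref{hardy} and to Parseval's identity.

To pass to $L^p(\T)$ we separate the analytic and co-analytic parts of a function. The sharp inequality for this splitting is due to Kalaj \cite{Ka}, who built on work of Hollenbeck and Verbitsky \cite{HV}. It is also asymptotically an equality on functions made from $f_\lambda$, so the two constants can be multiplied without loss.

\begin{theorem}\label{mainL}
Let $1<p<\infty$ and $\kappa\ge\frac12$, and put
$$
D_p=\frac{2\pi}{\bigl(2\,\Gamma(1/p)\cos\frac{\pi}{2p}\bigr)^{p}} .
$$
Let $f\in L^1(\T)$.
\begin{itemize}
\item[(i)] If $p\le2$, then $\sum_{n\in\Z}(|n|+\kappa)^{p-2}|\widehat f(n)|^p\le D_p\|f\|_{L^p(\T)}^p$.
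\item[(ii)] If $p\ge2$, then $\sum_{n\in\Z}(|n|+\kappa)^{p-2}|\widehat f(n)|^p\ge D_p\|f\|_{L^p(\T)}^p$.
\end{itemize}
In both cases $D_p$ is best possible.
\end{theorem}

Proposition~\ref{radial} also shows that \eqref{hilbert} and \eqref{hardy} are the cases $p=2$ and $p=1$ of a single inequality, whose constant does not depend on $p$. It extends to the Carleson measures on $[0,1)$ that occur in \cite{AGR}.

\begin{corollary}\label{majorant}
Let $0<p\le2$ and $f(z)=\sum_{n\ge0}a_nz^n\in H^p$. Then
\begin{equation}\label{eq:majorant}
\int_0^1\Bigl(\sum_{n\ge0}|a_n|r^n\Bigr)^p\frac{dr}{\sqrt r}\le\pi\|f\|_{H^p}^p .
\end{equation}
If $\mu$ is a positive Borel measure on $[0,1)$ with $\mu([t,1))\le1-t$ for all $t\in[0,1)$, then \eqref{eq:majorant} also holds with $d\mu(r)$ in place of $dr/\sqrt r$. The constant $\pi$ cannot be lowered, even for $d\mu(r)=dr$.
\end{corollary}

Our last result concerns the Fourier transform $\widehat f(\xi)=\int_\R f(x)e^{-ix\xi}\,dx$. It gives the best constant in Pitt's inequality on the line in every case in which the two Lebesgue exponents agree.

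\begin{theorem}\label{pitt}
Let $1<p<\infty$ and $\max\{1/p,1/p'\}\le\gamma<1$. For every $f\in L^1(\R)$,
\begin{equation}\label{eq:pitt}
\bigl\||\xi|^{1/p'-\gamma}\widehat f\,\bigr\|_{L^p(\R)}\le
2\,\Gamma(1-\gamma)\sin\frac{\pi\gamma}2\ \bigl\||x|^{\gamma-1/p}f\bigr\|_{L^p(\R)},
\end{equation}
and the constant is best possible.
\end{theorem}

For $p=2$ this is the one-dimensional case of the theorem of Herbst and Beckner. For $\gamma=1/p$ it is the Hardy--Littlewood inequality for Fourier integrals.

Section 2 collects the known inequalities on which we rely. Section 3 contains the proofs of the results for the disc and the circle. Theorem~\ref{pitt} is proved in Section 4.

Throughout, $p'=p/(p-1)$, and $X\sim Y$ means that $X/Y\to1$. Sums, integrals and norms of nonnegative quantities may take the value $+\infty$.

\section{Definitions and previous results}

The results of this section are known. We include short proofs of Theorems~\ref{BKSZ} and \ref{Kalaj} in the form in which we use them.

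\subsection{Integral means and contractive inequalities}
Let $f$ be analytic in $\D$ and $0<p<\infty$. The means $M_p(r,f)$ are continuous and nondecreasing in $r$. Thus there is a positive measure $\sigma_{p,f}$ on $[0,1)$ such that
$$
\sigma_{p,f}([0,t])=M_p^p(\sqrt t,f),\qquad 0\le t<1 .
$$
Following \cite{BKSZ}, for $\beta>0$ we consider the functional of order $\beta$
$$
N_{\beta,p}(f)=\int_{[0,1)}(1-t)^{\beta-1}\,d\sigma_{p,f}(t).
$$
We have
\begin{equation}\label{Nnorm}
N_{\alpha+2,p}(f)=\|f\|_{A^p_\alpha}^p,\qquad\alpha\ge-1 .
\end{equation}
This is immediate for $\alpha=-1$ and follows from Tonelli's theorem for $\alpha>-1$. Since $M_2^2(\sqrt t,f)=\sum_n|a_n|^2t^n$ and $nB(n,\beta)=1/c_\beta(n)$ for $n\ge1$, we also have
\begin{equation}\label{N2}
N_{\beta,2}(f)=\sum_{n\ge0}\frac{|a_n|^2}{c_\beta(n)},\qquad\beta>0 .
\end{equation}

The next theorem is Kulikov's consequence of the hyperbolic isoperimetric inequality.

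\begin{lettertheorem}[{\cite[Theorem 2.1]{Ku}}]\label{Kulikov}
Let $\rho>0$, let $f\not\equiv0$ be analytic in $\D$, and suppose that $u(z)=|f(z)|^\rho(1-|z|^2)$ tends to $0$ uniformly as $|z|\to1$. Put
$$
V(t)=\int_{\{u>t\}}\frac{dA(z)}{(1-|z|^2)^2}.
$$
Then $t\,(V(t)+1)$ is nonincreasing for $0<t<\max u$.
\end{lettertheorem}

The following inequality is due to Kulikov when $\beta_1\ge1$. Its extension to all positive orders, and the idea of obtaining this extension by analytic continuation, belong to Brevig, Kulikov, Seip and Zlotnikov. For Hardy spaces we shall use the order $1/2$.

\begin{lettertheorem}[\cite{Ku,BKSZ}]\label{BKSZ}
Let $0<\beta_1\le\beta_2$ and let $p_1,p_2>0$ satisfy $p_1/\beta_1=p_2/\beta_2$. If $f$ is analytic in a neighbourhood of $\overline\D$ and has no zeros on $\T$, then
$$
N_{\beta_2,p_2}(f)^{1/p_2}\le N_{\beta_1,p_1}(f)^{1/p_1}.
$$
\end{lettertheorem}

\begin{proof}
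Put $\rho=p_1/\beta_1$ and $N(\beta)=N_{\beta,\rho\beta}(f)$, and let $u$ and $V$ be as in Theorem~\ref{Kulikov}. By homogeneity we may assume that $\max u=1$.

We first show that $N$ extends analytically to $\re\beta>0$. For such $\beta$ and $0\le t\le1$ let
$$
m_\beta(t)=\frac1{2\pi}\int_0^{2\pi}|f(\sqrt te^{i\theta})|^{\rho\beta}\,d\theta .
$$
This is analytic in $\beta$. Since $f$ has no zeros near $\T$, we have $|m_\beta(1)-m_\beta(t)|\le C(1-t)$ on $[0,1]$, with $C$ locally uniform in $\beta$. For real $\beta>0$, the identity $(1-t)^{\beta-1}=1+(1-\beta)\int_0^t(1-x)^{\beta-2}dx$ gives
$$
N(\beta)=m_\beta(1)+(1-\beta)\int_0^1\bigl(m_\beta(1)-m_\beta(x)\bigr)(1-x)^{\beta-2}\,dx ,
$$
and the right-hand side is analytic for $\re\beta>0$.

By Theorem~\ref{Kulikov}, the right-continuous function $G(t)=t(V(t)+1)-1$ is nonincreasing on $(0,1)$. It is nonnegative, because $G(t)\ge t-1$ implies $G(1^-)\ge0$. Hence $G(t)=\nu((t,1])$ for a positive measure $\nu$ on $(0,1]$. For $\beta>1$, formula \eqref{Nnorm} gives
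\begin{align*}
N(\beta)&=(\beta-1)\int_\D\frac{u^\beta\,dA}{(1-|z|^2)^2}
=\beta(\beta-1)\int_0^1V(t)\,t^{\beta-1}\,dt\\
&=1+\beta(\beta-1)\int_0^1G(t)\,t^{\beta-2}\,dt .
\end{align*}
Therefore
\begin{equation}\label{laplace}
L(\beta):=\frac{N(\beta)-1}{\beta}=\int_{(0,1]}x^{\beta-1}\,d\nu(x),\qquad\beta>1 .
\end{equation}
After the substitution $x=e^{-y}$, the right-hand side is the Laplace transform of a positive measure. By Landau's theorem \cite[Chapter II, \S5]{Wi}, a finite abscissa of convergence of such a transform is a singular point. As $L$ is analytic for $\re\beta>0$, the integral converges and \eqref{laplace} holds for every $\beta>0$.

In particular, $L$ is nonnegative and nonincreasing on $(0,\infty)$. Bernoulli's inequality now gives
$$
N(\beta_2)\le1+\beta_2L(\beta_1)\le\bigl(1+\beta_1L(\beta_1)\bigr)^{\beta_2/\beta_1}=N(\beta_1)^{p_2/p_1}. \qedhere
$$
\end{proof}

\subsection{Analytic and co-analytic parts}
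The proof of the next theorem uses the method of subharmonic minorants of Pichorides, Verbitsky and Ess\'en, in the two-variable form introduced in \cite{HV}.

\begin{lettertheorem}[\cite{Ka}]\label{Kalaj}
Let $1<p\le2$, and let $g$ and $h$ be analytic polynomials with $h(0)=0$. Then
$$
\bigl\|(|g|^2+|h|^2)^{1/2}\bigr\|_{L^p(\T)}\le\frac1{\sqrt2\cos\frac\pi{2p}}\,\|g+\overline h\|_{L^p(\T)} .
$$
\end{lettertheorem}

\begin{proof}
For $p=2$ this is an identity, so let $p<2$. Put $x_0=\pi/(2p)$, $\tau=\tan x_0$ and
$$
U(re^{it})=r^{p/2}\cos(pt/2),\qquad r\ge0,\quad|t|\le\pi .
$$
The function $U$ is subharmonic in $\C$. Indeed, it is harmonic off $(-\infty,0]$, it is the maximum of two harmonic functions near each negative real point, and its means over circles centred at $0$ are positive. Since a concave function of $\re\zeta$ is superharmonic,
$$
\Phi(\zeta)=\Bigl(\frac{1+\re\zeta}{2\cos^2x_0}\Bigr)^{p/2}-\tau U(\zeta)
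$$
is superharmonic in $\D$ and continuous on $\overline\D$.

For $0\le x<\pi/2$ let $\psi(x)=(1+\tau\cos px)/\cos^px$. Then
$$
\psi'(x)=p\,\frac{\sin x-\tau\sin((p-1)x)}{\cos^{p+1}x}.
$$
The quotient $\sin x/\sin((p-1)x)$ decreases on $(0,\pi/2)$, because $x\cot x$ does, and it equals $\tau$ at $x_0$. Thus $\psi\le\psi(x_0)=\cos^{-p}x_0$, which means that $\Phi(e^{\pm2ix})\ge1$. By continuity and the minimum principle, $\Phi\ge1$ on $\overline\D$.

Taking $\zeta=2gh/(|g|^2+|h|^2)$, we obtain the pointwise inequality
$$
(|g|^2+|h|^2)^{p/2}\le(\sqrt2\cos x_0)^{-p}\,|g+\overline h|^p-\tau U(2gh),
$$
which is trivial where $g=h=0$. The function $U(2gh)$ is subharmonic and vanishes at the origin, so its mean over $\T$ is nonnegative. Integration over $\T$ completes the proof.
\end{proof}

\section{Proofs}

\subsection{Proof of Proposition \ref{radial}}
We may assume that $f\not\equiv0$. For $0<r<1$ put $f^{[r]}(z)=f(\sqrt r\,z)$. Since $\sigma_{p,f^{[r]}}([0,t])=\sigma_{p,f}([0,rt])$, we have
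$$
r^{b-1}N_{b,p}(f^{[r]})=\int_{[0,r)}(r-t)^{b-1}\,d\sigma_{p,f}(t).
$$
We multiply by $(1-r)^{b-1}$ and integrate in $r$, using
$$
\int_t^1(r-t)^{b-1}(1-r)^{b-1}\,dr=B(b,b)(1-t)^{2b-1}.
$$
Tonelli's theorem and \eqref{Nnorm} give the identity
\begin{equation}\label{abel}
\int_0^1N_{b,p}(f^{[r]})\,r^{b-1}(1-r)^{b-1}\,dr=B(b,b)\,N_{2b,p}(f)=B(b,b)\,\|f\|_{A^p_\alpha}^p .
\end{equation}

For all but countably many $r$, the function $f^{[r]}$ has no zeros on $\T$. Moreover $p/b=2/\gamma$, so Theorem~\ref{BKSZ} applies to the pairs $(b,p)$ and $(\gamma,2)$. If $p\le2$, then $b\le\gamma$, and by \eqref{N2} we get
\begin{equation}\label{local}
\Bigl(\sum_{n\ge0}\frac{|a_n|^2}{c_\gamma(n)}\,r^n\Bigr)^{p/2}=N_{\gamma,2}(f^{[r]})^{p/2}\le N_{b,p}(f^{[r]}).
\end{equation}
If $p\ge2$, then $\gamma\le b$ and \eqref{local} is reversed. Inserting this in \eqref{abel} proves both assertions. \qed

\subsection{Proof of Proposition \ref{beta}}
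Fix $0<r<1$. The numbers $(1-r)^\gamma c_\gamma(n)r^n$, $n\ge0$, are positive and have sum $1$. If $p\le2$, we apply H\"older's inequality for this probability distribution to the sequence $|a_n|/c_\gamma(n)$. Since $\gamma p/2=b$, the result is
\begin{equation}\label{holder}
(1-r)^\gamma\sum_{n\ge0}c_\gamma(n)^{1-p}|a_n|^pr^n\le(1-r)^{b}\Bigl(\sum_{n\ge0}\frac{|a_n|^2}{c_\gamma(n)}\,r^n\Bigr)^{p/2}.
\end{equation}
If $p\ge2$, this inequality is reversed. Now integrate \eqref{holder} against $r^{b-1}(1-r)^{-1}dr$. As
$$
\int_0^1r^{n+b-1}(1-r)^{\gamma-1}\,dr=B(n+b,\gamma),
$$
the left-hand side becomes the sum in \eqref{eq:beta}. The right-hand side becomes the integral in \eqref{eq:radial}. Proposition~\ref{radial} therefore gives \eqref{eq:beta} for $p\le2$ and its reverse for $p\ge2$.

To see that the constant is optimal, we test on $f_\lambda$ as $\lambda\uparrow\gamma$. Put $\varepsilon=2b-p\lambda$, so that $\varepsilon\downarrow0$. We use two standard facts: $c_\lambda(n)\sim n^{\lambda-1}/\Gamma(\lambda)$ as $n\to\infty$, locally uniformly in $\lambda>0$, and $\sum_{n\ge1}n^{-1-\varepsilon}\sim1/\varepsilon$. Since $|f_\lambda|^p=|f_{p\lambda/2}|^2$, formulas \eqref{Nnorm} and \eqref{N2} give
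\begin{equation}\label{testnorm}
\|f_\lambda\|_{A^p_\alpha}^p=\sum_{n\ge0}\frac{c_{p\lambda/2}(n)^2}{c_{2b}(n)}\sim\frac{\Gamma(2b)}{\Gamma(b)^2}\cdot\frac1\varepsilon=\frac1{B(b,b)\,\varepsilon}.
\end{equation}
In the same way, for any positive weights with $w_n\sim Kn^{p-1-2b}$, where $K>0$,
\begin{equation}\label{testsum}
\sum_{n\ge0}w_n\,c_\lambda(n)^p\sim\frac{K}{\Gamma(\gamma)^p\,\varepsilon}.
\end{equation}
Finally, $B(n+b,\gamma)\sim\Gamma(\gamma)n^{-\gamma}$, and hence
\begin{equation}\label{asymp}
c_\gamma(n)^{1-p}B(n+b,\gamma)\sim\Gamma(\gamma)^p\,n^{p-1-2b}.
\end{equation}
Thus the quotient of the two sides of \eqref{eq:beta}, evaluated at $f_\lambda$, tends to $1$. \qed

\subsection{Proof of Theorem \ref{mainH}}
We take $\alpha=-1$, so that $b=1/2$, $\gamma=1/p$ and $B(b,b)=\pi$. Both inequalities follow from Proposition~\ref{beta} and the next lemma.

\begin{lemma}\label{weights}
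Let $0<p<\infty$, $\gamma=1/p$ and $\kappa\ge\max\{1/2,\gamma/2\}$. If $p\le2$, then
$$
c_\gamma(n)^{1-p}B(n+\tfrac12,\gamma)\ge\Gamma(\gamma)^p\,(n+\kappa)^{p-2},\qquad n\ge0 .
$$
If $p\ge2$, the reverse inequality holds.
\end{lemma}

\begin{proof}
Put $v_n=c_\gamma(n)^{1-p}B(n+\frac12,\gamma)(n+\kappa)^{2-p}$. By \eqref{asymp}, $v_n\to\Gamma(\gamma)^p$. It is enough to show that $(v_n)$ is nonincreasing for $p\le2$ and nondecreasing for $p\ge2$. We have
$$
\frac{v_{n+1}}{v_n}=\Bigl(\frac{n+1}{n+\gamma}\Bigr)^{p-1}\,
\frac{n+\frac12}{n+\frac12+\gamma}\,
\Bigl(\frac{n+\kappa+1}{n+\kappa}\Bigr)^{2-p}.
$$
The function $k(x)=1/(n+x)$ is convex and decreasing on $(0,\infty)$. Let $X$ be its mean over the interval with endpoints $\gamma$ and $1$, with $X=k(1)$ if $\gamma=1$. Let $Y$ be its mean over $[\frac12,\frac12+\gamma]$, and $Z$ its mean over $[\kappa,\kappa+1]$. Since $(p-1)(1-\gamma)=(p-1)^2/p=p-2+\gamma$,
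\begin{align*}
\log\frac{v_{n+1}}{v_n}&=(p-1)(1-\gamma)X-\gamma Y+(2-p)Z\\
&=\frac{(p-1)^2}p\,(X-Y)+(2-p)(Z-Y).
\end{align*}

The mean of a convex function over an interval with a fixed centre increases with the length of the interval. The intervals defining $X$ and $Y$ have the same centre $(1+\gamma)/2$, and their lengths are $|1-\gamma|$ and $\gamma$. Hence $X\le Y$ if $p\le2$, and $X\ge Y$ if $p\ge2$.

Moreover, $Z\le Y$ for every $p$. If $\gamma\le1$, then $Z$ is at most the mean of $k$ over $[\frac12,\frac32]$, which is at most $Y$ because $k$ decreases. If $\gamma>1$, then $Z$ is at most the mean of $k$ over $[\frac\gamma2,\frac\gamma2+1]$. This interval has centre $(1+\gamma)/2$ and length less than $\gamma$, so that mean is again at most $Y$.

It follows that $\log(v_{n+1}/v_n)\le0$ for $p\le2$ and $\log(v_{n+1}/v_n)\ge0$ for $p\ge2$.
\end{proof}

It remains to prove optimality. By \eqref{testnorm}, and by \eqref{testsum} with $w_n=(n+\kappa)^{p-2}$,
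$$
\lim_{\lambda\uparrow1/p}\frac{\sum_{n\ge0}(n+\kappa)^{p-2}c_\lambda(n)^p}{\|f_\lambda\|_{H^p}^p}=\frac\pi{\Gamma(1/p)^p}=C_p .
$$
So $C_p$ can be neither decreased in (i) nor increased in (ii). \qed

\subsection{Proof of Theorem \ref{mainL}}
(i) By density and Fatou's lemma, we may assume that $f$ is a trigonometric polynomial. Write $f=g+\overline h$ on $\T$, where
$$
g(z)=\sum_{n\ge0}\widehat f(n)z^n,\qquad h(z)=\sum_{n\ge1}\overline{\widehat f(-n)}\,z^n .
$$
We apply, in turn, Theorem~\ref{mainH}(i), the inequality $|g|^p+|h|^p\le2^{1-p/2}(|g|^2+|h|^2)^{p/2}$, and Theorem~\ref{Kalaj}. This gives
\begin{align*}
\sum_{n\in\Z}(|n|+\kappa)^{p-2}|\widehat f(n)|^p
&\le C_p\bigl(\|g\|_{H^p}^p+\|h\|_{H^p}^p\bigr)\\
&\le\frac{2^{1-p/2}\,C_p}{\bigl(\sqrt2\cos\frac\pi{2p}\bigr)^p}\,\|f\|_{L^p(\T)}^p
=D_p\|f\|_{L^p(\T)}^p .
\end{align*}

(ii) Since $\cos\frac\pi{2p'}=\sin\frac\pi{2p}$, the reflection formula for the Gamma function gives
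$$
D_p^{1/p}D_{p'}^{1/p'}=\frac{\pi}{\Gamma(1/p)\Gamma(1/p')\sin(\pi/p)}=1 .
$$
Let $S$ denote the sum in (ii), which we may assume to be finite. Note that $(p-2)/p+(p'-2)/p'=0$. For every trigonometric polynomial $\varphi$, H\"older's inequality and part (i) for the exponent $p'$ yield
\begin{align*}
\Bigl|\frac1{2\pi}\int_0^{2\pi}f\,\overline\varphi\,d\theta\Bigr|
&\le S^{1/p}\Bigl(\sum_{n\in\Z}(|n|+\kappa)^{p'-2}|\widehat\varphi(n)|^{p'}\Bigr)^{1/p'}\\
&\le(S/D_p)^{1/p}\,\|\varphi\|_{L^{p'}(\T)} .
\end{align*}
By duality and the uniqueness of Fourier coefficients, $f\in L^p(\T)$ and $D_p\|f\|_{L^p(\T)}^p\le S$.

To prove optimality in both ranges, take $f=2\re f_\lambda$ with $\lambda\uparrow1/p$, and put $\varepsilon=1-p\lambda$. Then $\widehat f(n)=c_\lambda(|n|)$ for $n\ne0$, so \eqref{testsum} gives
$$
\sum_{n\in\Z}(|n|+\kappa)^{p-2}|\widehat f(n)|^p\sim\frac2{\Gamma(1/p)^p\,\varepsilon}.
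$$
For $0<\theta\le\pi$ we have $f_\lambda(e^{\pm i\theta})=(2\sin\frac\theta2)^{-\lambda}e^{\pm i\lambda(\pi-\theta)/2}$. Hence
$$
\|f\|_{L^p(\T)}^p=\frac{2^p}\pi\int_0^\pi\Bigl(2\sin\frac\theta2\Bigr)^{\varepsilon-1}\cos^p\frac{\lambda(\pi-\theta)}2\,d\theta
\sim\frac{\bigl(2\cos\frac\pi{2p}\bigr)^p}{\pi\varepsilon}.
$$
The quotient of these two quantities tends to $D_p$. \qed

\subsection{Proof of Corollary \ref{majorant}}
Let $\gamma=1/p$ and $\Psi(r)=(\sum_n|a_n|r^n)^p$. Since $\sum_nc_\gamma(n)r^n=(1-r)^{-1/p}$, the Cauchy--Schwarz inequality gives
$$
\Psi(r)\le(1-r)^{-1/2}\Bigl(\sum_{n\ge0}\frac{|a_n|^2}{c_\gamma(n)}\,r^n\Bigr)^{p/2}.
$$
Thus \eqref{eq:majorant} follows from Proposition~\ref{radial} with $\alpha=-1$.

The function $\Psi$ is continuous and nondecreasing, so each nonempty set $\{\Psi\ge y\}$ is an interval $[t,1)$. Integrating the hypothesis on $\mu$ with respect to $y$, we find
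$$
\int_{[0,1)}\Psi\,d\mu\le\int_0^1\Psi(r)\,dr\le\pi\|f\|_{H^p}^p .
$$
For $f=f_\lambda$ we have $\int_0^1\Psi(r)\,dr=1/\varepsilon$, where $\varepsilon=1-p\lambda$. By \eqref{testnorm}, $\pi$ is optimal. \qed

\section{Norm of the Fourier transform between weighted $L^p$ spaces}

In this section we prove Theorem~\ref{pitt}. We first transfer Theorem~\ref{mainL} to the line. We then observe that, for fixed $\gamma$, the inequalities \eqref{eq:pitt} all concern the same symmetric operator, and that the transferred estimate is an endpoint bound for it. For $0<\gamma<1$ put
\begin{equation}\label{Kgamma}
K_\gamma=2\int_0^\infty\frac{\cos y}{y^{\gamma}}\,dy
=2\,\Gamma(1-\gamma)\sin\frac{\pi\gamma}2=\frac{\pi}{\Gamma(\gamma)\cos\frac{\pi\gamma}2},
\end{equation}
where the integral converges as an improper integral.

\begin{lemma}\label{line}
Let $1<p\le2$, and let $f$ be a bounded measurable function on $\R$ with compact support. Then
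$$
\int_\R|\xi|^{p-2}|\widehat f(\xi)|^p\,d\xi\le K_{1/p}^p\int_\R|f(x)|^p\,dx .
$$
\end{lemma}

\begin{proof}
Take $R$ so large that $f$ is supported in $(-\pi R,\pi R)$, and define $F(e^{i\theta})=f(R\theta)$ for $|\theta|\le\pi$. Then
$$
\widehat F(n)=\frac{\widehat f(n/R)}{2\pi R},\qquad
\|F\|_{L^p(\T)}^p=\frac{\|f\|_{L^p(\R)}^p}{2\pi R}.
$$
Theorem~\ref{mainL}(i) with $\kappa=1$ gives
$$
\frac1R\sum_{n\in\Z}\Bigl(\frac{|n|+1}R\Bigr)^{p-2}\bigl|\widehat f(n/R)\bigr|^p
\le(2\pi)^{p-1}D_p\|f\|_{L^p(\R)}^p=K_{1/p}^p\|f\|_{L^p(\R)}^p .
$$
The left-hand side is the integral of a step function which is constant on each interval $[n/R,(n+1)/R)$. Since $\widehat f$ is continuous, these step functions converge to $|\xi|^{p-2}|\widehat f(\xi)|^p$ at every $\xi\ne0$ as $R\to\infty$. Fatou's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pitt}]
Fix $\gamma\in[1/2,1)$ and let $d\omega(x)=dx/|x|$. Let $\mathcal E$ be the space of bounded measurable functions with compact support in $\R\setminus\{0\}$. For $h\in\mathcal E$ define
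$$
Th(\xi)=\int_\R|x\xi|^{1-\gamma}e^{-ix\xi}\,h(x)\,d\omega(x).
$$
If $f=|x|^{-\gamma}h$, then $Th=|\xi|^{1-\gamma}\widehat f$, and
$$
\|h\|_{L^p(\omega)}=\bigl\||x|^{\gamma-1/p}f\bigr\|_{L^p(\R)},\qquad
\|Th\|_{L^p(\omega)}=\bigl\||\xi|^{1/p'-\gamma}\widehat f\,\bigr\|_{L^p(\R)} .
$$
Put $q=1/\gamma\in(1,2]$. The hypothesis on $\gamma$ says that $q\le p\le q'$.

By Lemma~\ref{line}, $T$ has norm at most $K_\gamma$ on $L^q(\omega)$. The kernel of $T$ is symmetric, so
$$
\int_\R(Th_1)\,h_2\,d\omega=\int_\R h_1\,(Th_2)\,d\omega,\qquad h_1,h_2\in\mathcal E .
$$
By duality, $T$ also has norm at most $K_\gamma$ on $L^{q'}(\omega)$. The Riesz--Thorin theorem gives the same bound on $L^p(\omega)$, which is \eqref{eq:pitt} for $f\in\mathcal E$. For a general $f\in L^1(\R)$, we apply this to the restriction of $f$ to the set where $1/j\le|x|\le j$ and $|f(x)|\le j$. The Fourier transforms of these restrictions converge uniformly to $\widehat f$ as $j\to\infty$, and Fatou's lemma gives \eqref{eq:pitt}.

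For the lower bound, let $h_R$ be the indicator function of $\{1/R\le|x|\le R\}$, where $R>1$. Then $\|h_R\|_{L^p(\omega)}^p=4\log R$ and
$$
Th_R(\xi)=2\int_{|\xi|/R}^{|\xi|R}\frac{\cos y}{y^\gamma}\,dy .
$$
Let $0<\delta<K_\gamma$. By \eqref{Kgamma} there is $M>1$, independent of $R$, such that $Th_R(\xi)\ge K_\gamma-\delta$ whenever $M/R\le|\xi|\le R/M$. For $R>M$ it follows that
$$
\frac{\|Th_R\|_{L^p(\omega)}^p}{\|h_R\|_{L^p(\omega)}^p}\ge(K_\gamma-\delta)^p\,\frac{\log(R/M)}{\log R}.
$$
Letting $R\to\infty$ and then $\delta\to0$, we see that $K_\gamma$ is best possible.
\end{proof}

\begin{remark}
Some restriction on $\kappa$ is needed in Theorem~\ref{mainH}(i). The choice $f=1$ forces $\kappa^{p-2}\le C_p$, while $C_p\to0$ as $p\to0$. We do not determine the best constant for $\kappa=1$ and $p<1/2$. Our argument also does not cover Pitt's inequality with two different Lebesgue exponents, or with radial weights on $\R^d$ for $d\ge2$.
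\end{remark}

\end{document}
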